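\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Av}{Av}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sn{\mathbb{S}^{n-1}}
\def\cG{\mathcal G}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\jp#1{\langle #1\rangle}
\def\tn#1{|\!|\!|#1|\!|\!|}

\title[$L^p$ regularity and conical refraction]{Sharp $L^p$ regularity of symmetric hyperbolic systems with conical refraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
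\subjclass{Primary 35L45; Secondary 35S30, 42B30, 35Q61}
\keywords{Symmetric hyperbolic systems, variable multiplicities, $L^p$ estimates, crystal optics}

\begin{document}

\begin{abstract}
We prove fixed-time $L^p$ estimates for real symmetric hyperbolic systems with variable coefficients whose characteristic roots cross conically, in either of the two generic ways described by Braam and Duistermaat (1993). The critical loss of derivatives is $(n-1)|1/p-1/2|$, as for the wave equation. Every larger loss is admissible on bounded time intervals. The endpoint estimate, together with its Hardy space version, holds for small times, and for all times if the crossings are of elliptic type. This carries the theorems of Seeger, Sogge and Stein (1991) and of Kamotski and Ruzhansky (2007) over to systems with non-differentiable roots. As an application we obtain the sharp $L^p$ regularity of Maxwell's equations in inhomogeneous biaxial crystals, under an explicit open condition on the optic axes.
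\end{abstract}

\maketitle

\section{Introduction}

This paper is about the $L^p$ regularity, at a fixed time, of solutions to first order symmetric hyperbolic systems with variable coefficients. We ask how many derivatives are lost when the characteristic roots cross conically, as they do in crystal optics and anisotropic elasticity. The roots are then not differentiable, and the propagator is not a Fourier integral operator.

In $L^2$ nothing is lost. Together with finite propagation speed and Sobolev embedding, this gives a local $L^p$ estimate with a loss of $n|1/p-1/2|$ derivatives for every symmetric system in $\R^n$. For the wave equation, Peral \cite{Pe} and Miyachi \cite{Mi} showed that the correct loss is
\begin{equation}\label{eq:mp}
m_p=(n-1)\left|\frac1p-\frac12\right|.
\end{equation}
Seeger, Sogge and Stein \cite{SSS} obtained the same bound for non-degenerate Fourier integral operators, and hence for all strictly hyperbolic problems.

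Variable multiplicities were admitted by Kamotski and Ruzhansky \cite{KR}. They proved the estimate with loss \eqref{eq:mp} when the principal symbol has smooth eigenvalues and smooth eigenspaces, under a finite type condition on the Poisson brackets of the eigenvalues. Time-dependent characteristics and triangular systems were recently treated by Ruzhansky and Sabitbek \cite{RS}. These results rest on representations of the solution by iterated Fourier integral operators, which require smooth roots.

A crossing of two eigenvalues of a real symmetric matrix, however, typically has codimension two and the shape of a cone. Braam and Duistermaat \cite{BD} showed that there are two generic normal forms at such a point, called hyperbolic and elliptic. In the first case rays reach the crossing and exchange energy there. In the second they spiral around it with unbounded frequency. Microlocal solutions and parametrices were constructed by Colin de Verdi\`ere \cite{CdV} and by Nolan and Uhlmann \cite{NU}, and the non-generic involutive case was analysed by Melrose and Uhlmann \cite{MU}. The related semiclassical problem has a well developed $L^2$ theory, see Hagedorn \cite{Ha}, Fermanian Kammerer and G\'erard \cite{FG}, and \cite{FGH,Cu}. For biaxial crystals there are dispersive estimates by Liess \cite{Li} in the homogeneous case and Strichartz estimates by Schippa and Schnaubelt \cite{SS} in the inhomogeneous one. We know of no earlier fixed-time $L^p$ estimate at a generic conical crossing which improves on Sobolev embedding.

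Our aim is to show that \eqref{eq:mp} is the critical loss at both kinds of generic crossing. We work with systems
\begin{equation}\label{eq:L}
L=D_t+\sum_{j=1}^nA_j(t,x)D_{x_j}+A_0(t,x),\qquad D=-i\partial,\quad n\ge2,
\end{equation}
where $A_1,\dots,A_n$ are real symmetric $N\times N$ matrices and $A_0$ is an arbitrary complex matrix. All coefficients are smooth and bounded, with all their derivatives, on $\R^{1+n}$.

The letters $C,c$ stand for positive constants which may change from line to line, and $\alpha\sim\beta$ means $c\alpha\le\beta\le C\alpha$. We write $\jp\xi=(1+|\xi|^2)^{1/2}$ and $\{a,b\}=X_ab=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$. The class of smooth symbols with all derivatives bounded is $S(1)$. Finally, $W^{\sigma,p}=\jp D^{-\sigma}L^p$ and $\mathfrak h^{\sigma,1}=\jp D^{-\sigma}\mathfrak h^1$, where $\mathfrak h^1$ is the local Hardy space of Goldberg \cite{Go}.

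\section{Main results}

Let $U(t,s)$ be the propagator of $L$, and put
\[
A(t,x,\xi)=\sum_{j=1}^nA_j(t,x)\xi_j,\qquad \Delta=\det(\tau+A),\qquad c_0=\sup_{t,x,\,|\xi|=1}\|A(t,x,\xi)\|.
\]
A point $(t,x,\tau,\xi)$ with $\xi\ne0$ is a \emph{multiple characteristic} if $-\tau$ is a multiple eigenvalue of $A(t,x,\xi)$. The Hamilton field of $\Delta$ in $T^*\R^{1+n}$ vanishes there, and its linearisation is the \emph{fundamental matrix} $F$. We call the point \emph{conical} if the Hessian of $\Delta$ in $(\tau,\xi)$ has rank three. Our main result is the following.

\begin{thm}\label{thm:main}
Let $K\subset\R^n$ be compact and let $T>0$. Assume that every multiple characteristic with $0\le t\le T$ and $\dist(x,K)\le3c_0T$ has one of the following properties:
\begin{itemize}
\item[(I)] the eigenvalue $-\tau$ has constant multiplicity near $(t,x,\xi)$;
\item[(II)] $F$ has a non-zero real eigenvalue;
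\item[(III)] $F$ has a non-zero imaginary eigenvalue, and the point is conical.
\end{itemize}
Let $1<p<\infty$ and $\sigma\in\R$. Then, for every $m>m_p$,
\begin{equation}\label{eq:main}
\|U(t,s)u_0\|_{W^{\sigma,p}}\le C\|u_0\|_{W^{\sigma+m,p}},\qquad \supp u_0\subset K,\quad s,t\in[0,T].
\end{equation}
Moreover, \eqref{eq:main} holds with $m=m_p$ in each of the following cases:
\begin{itemize}
\item[(a)] the points of type {\rm(II)} are conical and $|t-s|\le T_0$, where $T_0>0$ depends only on $L$, $K$ and $T$;
\item[(b)] there are no points of type {\rm(II)}.
\end{itemize}
\end{thm}

We comment on the assumptions. They involve only the principal symbol. At a conical point, (II) and (III) are the hyperbolic and the elliptic case of \cite{BD}, and one of them holds exactly when $F$ is not nilpotent. Both are open conditions. Condition (II) says that $\Delta$ is effectively hyperbolic, and it does not require the crossing set to be a manifold. Condition (I) accommodates the stationary modes of Maxwell's equations and of elasticity written as a first order system.

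The exponent $m_p$ cannot be lowered. Suppose that over an interior point of $K$ there is a simple eigenvalue whose Hessian in $\xi$ has rank $n-1$. For small $t-s\ne0$ the corresponding microlocal component of $U(t,s)$ is an elliptic Fourier integral operator of order zero whose phase has a $\xi$-Hessian of rank $n-1$. By \cite{SSS}, such an operator loses exactly $m_p$ derivatives.

Two questions remain open here. We make no claim at crossings with nilpotent $F$, which include involutive points and transitions between (II) and (III). We also do not decide the endpoint $m=m_p$ for large times when points of type (II) are present.

Theorem \ref{thm:main} will be deduced from its counterpart for $p=1$.

\begin{thm}\label{thm:hardy}
Let the assumptions of Theorem \ref{thm:main} hold with $2c_0T$ in place of $3c_0T$. Let $\chi\in C_0^\infty(\R^n)$ be supported sufficiently close to $K$. Then $U(t,s)\chi$ is bounded from $\mathfrak h^{\sigma+m,1}$ to $\mathfrak h^{\sigma,1}$, uniformly in $s,t\in[0,T]$, for all $\sigma\in\R$ and $m>(n-1)/2$. In cases {\rm(a)} and {\rm(b)} one may take $m=(n-1)/2$.
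\end{thm}

Complex interpolation with the energy estimate (see \cite{Tr}) gives Theorem \ref{thm:main} for $p\le2$. For $p>2$ we use duality: $U(t,s)^*$ is the propagator of $L^*$ from $t$ to $s$, and we apply the case $p<2$ to $L^*$ and the $c_0T$-neighbourhood of $K$.

To prove Theorem \ref{thm:hardy} we split the data into the wave packets of \cite{SSS}. For a Fourier integral operator each packet stays bounded in $L^1$, a fact that underlies the function spaces of \cite{Sm,RoS}. Here a packet at distance $r$ from the crossing may spread. We show that its $L^1$ norm grows at most by a factor $r^{-\eta}$, for any $\eta>0$, in case (II), and by $r^{-7/4}$ in case (III). In cases (a) and (b) a power greater than one of these bounds is integrable over the directions, and this suffices for the endpoint. Near the crossing we dilate phase space by a factor depending on the position of the packet, which produces a uniformly bounded family of local problems; compare the use of dilations in \cite[Section 4]{CoRu}.

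Now consider Maxwell's equations
\begin{equation}\label{eq:Maxwell}
\varepsilon(x)\partial_t\mathbf E=\curl\mathbf H,\qquad \partial_t\mathbf H=-\curl\mathbf E,\qquad x\in\R^3,
\end{equation}
with $\varepsilon$ real symmetric, uniformly positive, and bounded with all derivatives. The medium is \emph{biaxial} where the eigenvalues $\varepsilon_1<\varepsilon_2<\varepsilon_3$ are distinct. If $e_1,e_2,e_3$ are unit eigenvectors, the optic axes are spanned by the two locally smooth fields
\begin{equation}\label{eq:axes}
k=\sqrt{\varepsilon_3\frac{\varepsilon_2-\varepsilon_1}{\varepsilon_3-\varepsilon_1}}\;e_1\pm\sqrt{\varepsilon_1\frac{\varepsilon_3-\varepsilon_2}{\varepsilon_3-\varepsilon_1}}\;e_3 .
\end{equation}
For each of them write $\curl k=\alpha k+\beta\,\varepsilon k+\gamma e_2$ and set
\[
\mathcal D=\gamma^2-(\varepsilon_2-\varepsilon_1)(\varepsilon_3-\varepsilon_2)\alpha\beta .
\]

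\begin{thm}\label{thm:Maxwell}
Assume that, within distance $3c_0T$ of $K$, the medium is biaxial and $\mathcal D\ne0$ for both optic axes. Then the propagator of \eqref{eq:Maxwell} satisfies \eqref{eq:main} for $1<p<\infty$ and $m>2|1/p-1/2|$. The value $m=2|1/p-1/2|$ is admissible for small $|t-s|$, and for all $s,t\in[0,T]$ if $\mathcal D<0$ throughout. If $K$ has interior points, no smaller value is admissible.
\end{thm}

The condition $\mathcal D\neq0$ means that $\curl k$ does not lie on Hamilton's cone of internal conical refraction. It holds everywhere, for example, in a crystal with constant $\varepsilon_j$ which is uniformly twisted about $e_3$. Indeed, for $e_1=(\cos x_3,\sin x_3,0)$ and $e_3=(0,0,1)$, the vector $\curl k$ is a non-zero multiple of $e_1$, so that $\gamma=0$ and $\alpha=-\varepsilon_3\beta\ne0$.

\section{Proof of Theorem \ref{thm:hardy}}

We first describe the crossings and introduce a way of counting wave packets. We then state two propagation results, proved in Sections \ref{sec:hyp} and \ref{sec:ell}, and derive the theorem from them.

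Write $z=(x,\xi)$. At a point of type (II) or (III) the eigenvalue is exactly double, since otherwise $F=0$. In a smooth real orthonormal frame of the nearby two-dimensional spectral subspaces, $A$ acts as
\begin{equation}\label{eq:H0}
H_0=\begin{pmatrix}a+f_1&f_2\\ f_2&a-f_1\end{pmatrix}.
\end{equation}
The eigenvalues are $a\pm|f|$, where $f=(f_1,f_2)=|f|(\cos\vartheta,\sin\vartheta)$. The rotation by $\vartheta/2$, multiplied by $e^{i\vartheta/2}$, diagonalises $H_0$ and is a smooth single-valued function of $f/|f|$. Put
\[
E=\partial_tf+\{a,f\}\in\R^2,\qquad B=\{f_1,f_2\},\qquad (v_1,v_2)^\perp=(-v_2,v_1).
\]
Up to a non-vanishing factor, $\Delta=(\tau+a)^2-|f|^2$. The non-zero eigenvalues of $F$ are therefore proportional to those of $\operatorname{diag}(1,-1,-1)$ times the matrix of Poisson brackets of $\tau+a,f_1,f_2$, that is, to $\pm(|E|^2-B^2)^{1/2}$. Thus $|E|>|B|$ in case (II) and $|E|<|B|$ in case (III). The point is conical when $d_\xi f$ has rank two. By homogeneity, $f$ is then a submersion also on the sphere $|\xi|=1$.

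Each type is open in the set of multiple characteristics. We can thus fix a compact neighbourhood $K'$ of $K$ such that the assumptions hold slightly beyond distance $2c_0T$ from $K'$. We take $\chi$ supported in the interior of $K'$.

In case (III) the sets $\Sigma_t=\{z:f(t,z)=0\}$ are symplectic of codimension two. Let
\begin{equation}\label{eq:a0}
a_0=a+\kappa\cdot f,\qquad \kappa=E^\perp/B,\qquad |\kappa|<1.
\end{equation}
On $\Sigma_t$ we have $(\partial_t+X_{a_0})f=E+B\kappa^\perp=0$, so the flow of $a_0$ maps $\Sigma_s$ to $\Sigma_t$. Its trajectories in $\Sigma_t$ do not depend on the frame, and we call them \emph{guiding curves}. Their speed in $x$ is at most $c_0$, because $\omega\cdot\partial_\xi a_0$ lies between the eigenvalues of $\omega\cdot\partial_\xi H_0$, which on $\Sigma_t$ is a compression of $A(t,x,\omega)$. Where the assumptions hold, type (III) is also closed. Hence every guiding curve used below exists on all of $[0,T]$.

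\medskip
Let $\lambda$ be a large dyadic number and let $h$ range over $\lambda/8\le1/h\le8\lambda$. We shall keep track of the dependence on $h$, with the following convention: \emph{points, curves, radii, cut-offs and real phases $\theta$ may depend on $\lambda$, but never on $h$}. All bounds are uniform in these parameters.

We use the variable $X=h^{-1/2}x$ and the Weyl quantisation $\Op_h(b)=b^w(h^{1/2}X,h^{1/2}D_X)$; see \cite{Zw} for the calculus. Then $hL=hD_t+\Op_h(A+hA')$ with $A'\in S(1)$, and
\begin{equation}\label{eq:hder}
[h\partial_h,\Op_h(b)]=\Op_h\big((h\partial_h+\tfrac12z\cdot\nabla)b\big).
\end{equation}
Let $\pi_z=\exp\big(ih^{-1/2}(\xi\cdot X-x\cdot D_X)\big)$ be the phase space translations. They satisfy $\pi_z\pi_{z'}=e^{i\theta/h}\pi_{z+z'}$. Fix $\phi$ with $\widehat\phi\in C_0^\infty$ and $\|\phi\|_{L^2}=1$, and put $\phi_z=\pi_z\phi$. With fixed $\phi^j\in\cS$ we have
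\begin{equation}\label{eq:dphi}
h\partial_h\phi_z=h^{-1/2}\sum_{j=1}^{2n}z_j\,\pi_z\phi^j .
\end{equation}

A family $u=u(h;X)$ is \emph{negligible} if its $L^2$ norm is $O(\lambda^{-\infty})$. Our families have Sobolev norms of polynomial growth, so this then holds in every Sobolev space. The family is \emph{localised} in $\Omega$ if $z\mapsto\jp{u,\phi_z}$ is negligible in $L^2(\R^{2n}\setminus\Omega)$. It is a \emph{molecule} at $z$ if
\[
u=e^{i\theta/h}\pi_z\psi,\qquad\text{with $\psi$ and $h\partial_h\psi$ bounded in $\cS$.}
\]
Molecules at $z$ are preserved by $\Op_h(b)$ if $|\partial^\alpha b|+|\partial^\alpha h\partial_hb|\le C_\alpha\lambda^{|\alpha|/2}$. Finally, $u$ has \emph{cost at most $W$ in $\Omega$} if, up to a negligible term, it is a finite sum
\begin{equation}\label{eq:cost}
\sum_je^{i\theta_j/h}\phi_{z_j}c_j,\qquad z_j\in\Omega,\quad \sum_j|c_j|\le W,
\end{equation}
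with $c_j\in\C^N$ independent of $h$.

\begin{lemma}\label{lem:cost}
Let $u=e^{i\theta/h}\pi_{z_0}\psi$ be localised in a bounded set $z_0+\Omega$, and let $c(h,z)=\jp{\psi,\phi_z}$. Suppose that $\Gamma\ge1$, $\mathfrak w(z)>0$, and
\[
\lambda^n\int_\Omega\mathfrak w^2\big(|c|^2+\Gamma^{-2}|h\partial_hc|^2\big)\,dz\le1\qquad\text{for all }h.
\]
Then $u$ has cost at most $C\Gamma^{1/2}\big(\lambda^n\int_\Omega\mathfrak w^{-2}dz\big)^{1/2}$ in $z_0+\Omega$.
\end{lemma}

\begin{proof}
Up to a negligible term, $\psi=(2\pi h)^{-n}\int_\Omega c\,\phi_z\,dz$. For fixed $z$ regard $(\lambda h)^{-n}c$ as a function of $1/(\lambda h)\in[1/8,8]$. Extend it by reflection and a cut-off to a function $b$ on $\R$. By the Cauchy--Schwarz inequality,
\[
\|\widehat b\|_{L^1}\le C\big(\Gamma^{1/2}\|b\|_{L^2}+\Gamma^{-1/2}\|b'\|_{L^2}\big).
\]
Fourier inversion now expresses $u$ as an integral of the families $e^{i\theta'/h}\phi_{z_0+z}$ against a measure in $(\theta',z)$ independent of $h$. A second application of Cauchy--Schwarz, in $z$, gives the stated bound for its mass. The integral can be approximated by finite sums, uniformly in $h$.
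\end{proof}

Write $\|\psi\|_{(k)}=\sum_{|\alpha+\beta|\le k}\|X^\alpha D^\beta\psi\|_{L^2}$. The choice $\mathfrak w=\jp{\lambda^{1/2}z}^{n+1}$ and \eqref{eq:dphi} bound the cost by
\begin{equation}\label{eq:cost2}
C\Gamma^{1/2}\big(\|\psi\|_{(n+2)}+\Gamma^{-1}\|h\partial_h\psi\|_{(n+1)}\big).
\end{equation}
In particular, molecules have bounded cost. An operator which maps molecules to molecules therefore increases cost at most by a constant factor.

The next lemma is Taylor's decoupling \cite{Ta}, with the dependence on the spectral gap made explicit. For a bounded function $d(t,z)>0$ on an open set, let $S^k_d$ be the class defined by $|\partial_{t,z}^\alpha b|\le C_\alpha d^{k-|\alpha|}$. The formal Weyl product is denoted by $\#$.

\begin{lemma}\label{lem:dec}
Let $H=\sum_{k\ge0}h^kH_k$, with $H_k\in S_d^0$ for $k\ge1$ and $H_0=a+V_0\Lambda V_0^*$. Assume that $a$ is a real scalar with $\nabla a\in S^0_d$, that $V_0\in S_d^0$ is unitary, and that $\Lambda\in S_d^1$ is Hermitian and block diagonal, the spectra of different blocks being at least $cd$ apart. Then there are formal series $V=\sum_{k\ge0}h^kV_k$ and $M=\sum_{k\ge1}h^kM_k$, with $M$ block diagonal, such that
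\[
(hD_t+H)\#V=V\#(hD_t+a+\Lambda+M),
\]
\[
V_k\in S_d^{-2k},\qquad M_k\in S_d^{1-2k},\qquad M_1-M_1^*\in S_d^0 .
\]
If $H$ is Hermitian, so is $M$. The same holds with $rhD_t$ in place of $hD_t$, $0\le r\le1$. The coefficients are given by local formulae which are smooth in $r$ and in the data.
\end{lemma}

\begin{proof}
Conjugation by the formally unitary series $V_0\#(V_0^*\#V_0)^{-1/2}$ gives $hD_t+a+\Lambda+\sum_{k\ge1}h^kR_k$, with $R_k\in S_d^{1-2k}$ and $R_1-R_1^*\in S^0_d$. For $k=1,2,\dots$ in turn, conjugate by $\exp_\#(h^kK_k)$, where $K_k\in S_d^{-2k}$ is off-diagonal and $[\Lambda,K_k]$ cancels the off-diagonal part of the current $R_k$. This changes neither the lower powers of $h$ nor the diagonal part of $R_k$. If $R_k$ is Hermitian, then $K_k^*=-K_k$.
\end{proof}

Formal series are always realised by Borel summation and cut off outside the region in use. A \emph{cluster} is a group of eigenvalues of $A$ separated from the others. Lemma \ref{lem:dec} with $d=1$ assigns to it a \emph{block equation} $(hD_t+\Op_h(H))v=0$. It also assigns a series $\Pi=V\#\Pi^0\#V^{-1}$, where $\Pi^0$ is the coordinate projection onto the block.

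The series $\Pi$ is idempotent and commutes with $hL$. These properties and its leading term determine it: the leading term of the difference of two such series would be off-diagonal and would commute with $A$. In particular $\Pi\#\Pi'=0$ for disjoint clusters. We write $\widehat\Pi=\Op_h(\Pi)$, and say that $u$ \emph{belongs to the cluster} if $u-\widehat\Pi u$ is negligible. By the energy estimate, such data evolve by the block equation, up to negligible errors, as long as its solution stays localised in the region of the reduction.

We need two more standard tools. The first is a positive commutator estimate, cf.\ \cite[Chapter 2]{Iv}.

\begin{lemma}\label{lem:escape}
Let $v$ be an $L^2$-bounded solution of $(hD_t+\Op_h(H_0+hH_1))v=0$ on a bounded time interval, with $H_0,H_1\in S(1)$ and $H_0$ Hermitian. Let $\Psi(t,z)$ be real with $\nabla_{t,z}\Psi\in S(1)$. Suppose that $\partial_t\Psi+\{H_0,\Psi\}\ge0$ on a fixed neighbourhood of a set in which $v$ is localised. If $v$ is initially localised in $\{\Psi\ge0\}$, then it is localised in $\{\Psi\ge-1\}$ at later times.
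\end{lemma}

\begin{proof}
Let $b,b_1\ge0$ be decreasing functions of $\Psi$, supported in $\{\Psi<0\}$, with $b=1$ for $\Psi\le-1/2$ and $b_1=1$ near $\supp b$. The sharp G\aa rding inequality for systems gives
\[
\frac d{dt}\|\Op_h(b)v\|^2\le C\|\Op_h(b)v\|^2+Ch\|\Op_h(b_1)v\|^2+O(h^\infty).
\]
By induction, $\|\Op_h(b)v\|=O(h^{k/2})$ for all such $b$ and all $k$.
\end{proof}

The second is the moving frame from the theory of coherent states \cite{CR}. Let $\gamma(t)$ be a trajectory of a real scalar Hamiltonian $\mu$, and let $T_k\mu$ be its Taylor polynomial of degree $k$ at $\gamma(t)$. Let $J(t)$ be a symplectic solution of the linearised equations, with metaplectic lift $\cM(t)$, which is independent of $h$. For a suitable $\theta(t)$, the substitution
\begin{equation}\label{eq:frame}
v=e^{i\theta(t)/h}\pi_{\gamma(t)}\cM(t)\psi
\end{equation}
in $(hD_t+\Op_h(H))v=0$ replaces $H$ by $(H-T_2\mu)(t,\gamma(t)+J(t)z)$. If $\cM$ is omitted, one obtains $(H-T_1\mu)(t,\gamma(t)+z)$.

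We can now state the two propagation results.

\begin{prop}\label{prop:hyp}
Consider an eigenvalue of $A(t_0,z_0)$ which is simple or of type {\rm(I)} or {\rm(II)}. There are neighbourhoods $I$ of $t_0$ and $\cO$ of $z_0$ with the following property. Let $s,t\in I$, and let $u$ be a molecule at $z\in\cO$ which belongs at time $s$ to the cluster of this eigenvalue. In the first two cases $U(t,s)u$ has bounded cost. In case {\rm(II)} its cost is at most
\[
C_\eta\big(r(s,z)+\lambda^{-1/2}\big)^{-\eta}\qquad\text{for every }\eta>0,
\]
where $r(s,z)\ge0$ is independent of $\lambda$. If the point is conical and $|\xi_0|=1$, then for all $y$ and $\rho>0$
\begin{equation}\label{eq:measure}
\big|\{\omega\in\Sn:\ |(y,\omega)-z|\le\rho\text{ for some }z\in\cO\text{ with }r(s,z)\le\rho\}\big|\le C\rho .
\end{equation}
\end{prop}

\begin{prop}\label{prop:ell}
Let $\gamma_0$ be a guiding curve and let $s,t\in[0,T]$. Let $u$ be a molecule at a point $z$ sufficiently close to $\gamma_0(s)$, belonging to the corresponding cluster of type {\rm(III)}. Then $U(t,s)u$ belongs to this cluster and is localised within distance $C(|z-\gamma_0(s)|+\lambda^{-1/4})$ of $\gamma_0(t)$. Its cost is at most
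\[
C\big(\dist(z,\Sigma_s)+\lambda^{-1/2}\big)^{-7/4}.
\]
\end{prop}

Choose a maximal $\lambda^{-1/2}$-separated set $\{\omega_\nu\}\subset\Sn$, and let $\Av_\nu$ denote the average over it. Partition $\R^n$ into cubes $Q$ of side $\lambda^{-1/2}$.

\begin{prop}\label{prop:av}
There is a function $W\ge1$, depending on $\lambda$ and $s$, such that for every molecule $u$ at $z\in K'\times\Sn$ the family $U(t,s)u$ has cost at most $CW(z)$ in a fixed compact subset of $\{\xi\ne0\}$. The numbers $W_{Q,\nu}=\sup_{y\in Q}W(y,\omega_\nu)$ satisfy
\begin{equation}\label{eq:av}
\Av_\nu W_{Q,\nu}^{9/8}\le C_\eta\lambda^\eta\qquad\text{for every }\eta>0.
\end{equation}
In cases {\rm(a)} and {\rm(b)} this holds with $\eta=0$.
\end{prop}

\begin{proof}
Set $W=1$ for $y\notin K'$. Finite propagation speed, and Lemma \ref{lem:escape} with truncations of $C(1+|t-s|)\pm\log|\xi|$, show that the solutions are localised in a fixed compact set $\cK\subset\{\xi\ne0\}$. By compactness we may assume that $(s,z)$ is close to a fixed point. We split $u$ into the clusters given by the distinct eigenvalues at that point, and treat each piece separately.

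For a cluster of type (III) we use Proposition \ref{prop:ell}. Let $\rho\ge C\lambda^{-1/2}$. Since $f$ is a submersion on the sphere, the proportion of $\nu$ with $\dist((y,\omega_\nu),\Sigma_s)\le\rho$ for some $y\in Q$ is $O(\rho^2)$. As $\frac74\cdot\frac98<2$, the contribution to \eqref{eq:av} is bounded.

In case (a) the other clusters are covered by Proposition \ref{prop:hyp} with $\eta=1/2$. By \eqref{eq:measure} the corresponding proportion is $O(\rho)$, and the contribution is again bounded.

It remains to treat arbitrary times for a molecule $u$ in a cluster which is not of type (III). We show that $u(t)=U(t,s)u$ has cost $O(\lambda^\eta)$, and bounded cost in case (b).

First, $u(t)$ never enters a crossing of type (III). Let $\gamma_0$ be a guiding curve passing through $\cK$, with projector $\Pi$, and let $z'$ be close to $\gamma_0(t)$. By Proposition \ref{prop:ell} for $L^*$, the family $w=U(t,s)^*\widehat\Pi(t)^*\phi_{z'}$ is localised in a small neighbourhood of $\gamma_0(s)$ and equals $\widehat\Pi(s)^*w$ up to a negligible term. Hence
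\[
\jp{\widehat\Pi(t)u(t),\phi_{z'}}=\jp{\widehat\Pi(s)u,w}+O(\lambda^{-\infty})=O(\lambda^{-\infty}),
\]
because either $u$ is localised away from that neighbourhood or the two clusters are disjoint there. So $\widehat\Pi(t)u(t)$ is microlocally negligible in a fixed tube around $\gamma_0$.

Now cover $[0,T]\times\cK$ by finitely many small sets $I_j\times\cO_j$ on which Proposition \ref{prop:hyp} or \ref{prop:ell} applies to every cluster. Those centred at points of type (III) are chosen inside the tubes just found. Divide $[0,T]$ into a fixed number of short steps. On each step take a partition of unity $\sum b_j(z)=1$ near $\cK$, subordinate to those $\cO_j$ for which $I_j$ contains the step. Let $\Pi_j$ be the sum of the projectors of type (III) on the $j$-th set. At the beginning $t_1$ of the step,
\[
u(t_1)=\sum_j\Op_h(b_j)(1-\widehat\Pi_j)u(t_1)
\]
up to a negligible term. Insert a representation \eqref{eq:cost} of $u(t_1)$ on the right. Each $\Op_h(b_j)(1-\widehat\Pi_j)\phi_{z'}$ is a molecule, and its components of type (III) are $\lambda^{-1}$ times molecules. By Proposition \ref{prop:ell} these evolve with cost $O(\lambda^{-1+7/8})$. Proposition \ref{prop:hyp} applies to the other components. One step therefore multiplies the cost by at most $C_\eta\lambda^\eta$, and by a constant in case (b). The number of steps does not depend on $\eta$, which completes the proof.
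\end{proof}

\noindent\textit{Conclusion of the proof of Theorem \ref{thm:hardy}.}
Let $\varphi(\xi/\lambda)$ be a dyadic partition of unity, with $\varphi$ supported in $1/2\le|\xi|\le2$. As in \cite{SSS}, write $\varphi(\xi/\lambda)=\sum_\nu\widehat\Phi_\nu(\xi)$, where $\widehat\Phi_\nu$ is a bump function adapted to a box of length $\sim\lambda$ along $\omega_\nu$ and width $\sim\lambda^{1/2}$. Thus
\begin{equation}\label{eq:plate}
|\Phi_\nu(x)|\le C_k\lambda^{\frac{n+1}2}\big(1+\lambda|x\cdot\omega_\nu|+\lambda^{1/2}|x|\big)^{-k}.
\end{equation}
Let $\Phi_\nu'$ be a function of the same kind whose Fourier transform equals $(\lambda/\jp\xi)^{\sigma+m}$ on $\supp\widehat\Phi_\nu$. We claim that, in the Besov space $B^\sigma_{1,1}\subset\mathfrak h^{\sigma,1}$,
\begin{equation}\label{eq:one}
\|U(t,s)\chi\Phi'_\nu(\cdot-y)\|_{B^\sigma_{1,1}}\le C\lambda^\sigma W(y,\omega_\nu).
\end{equation}

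Take $\beta\in C_0^\infty(1/8,8)$ equal to one on $[1/4,4]$, and define
\[
\cR u(x)=\lambda^{\frac{n-1}2}\int\beta\big(1/(\lambda h)\big)\,u(h;h^{-1/2}x)\,d(1/h).
\]
This operation commutes with $U(t,s)\chi$. Multiply the Fourier transform of $\Phi'_\nu$ by
\[
1=\lambda^{-1/2}\int\beta_0\big(\lambda^{-1/2}(\xi\cdot\omega_\nu-1/h)\big)\,d(1/h),\qquad \beta_0\in C_0^\infty,\quad\textstyle\int\beta_0=1,
\]
and substitute $\xi=\omega_\nu/h+h^{-1/2}\Xi$. This shows that $\Phi_\nu'(\cdot-y)=\cR u$ for a molecule $u$ at $(y,\omega_\nu)$.

Conversely, for $z'=(x',\xi')$ in a compact subset of $\{\xi\neq0\}$, two integrations by parts in $1/h$ give
\[
|\cR(e^{i\theta/h}\phi_{z'})(x)|\le C\lambda^{\frac{n+1}2}\jp{\lambda(\xi'\cdot x+\theta')}^{-2}\jp{\lambda^{1/2}(x-x')}^{-n-1}
\]
for some $\theta'$. This function has bounded $L^1$ norm and spectrum in $|\xi|\sim\lambda$. The range of $U(t,s)\chi$ is supported in a fixed compact set, so after multiplication by a cut-off the negligible terms are negligible in $B^\sigma_{1,1}$. Proposition \ref{prop:av} now gives \eqref{eq:one} for $y\in K'$. For $y\notin K'$ the function $\chi\Phi'_\nu(\cdot-y)$ is itself negligible.

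By the atomic decomposition \cite{Go}, it suffices to bound $U(t,s)\chi\jp D^{-\sigma-m}\mathfrak a$ in $B^\sigma_{1,1}$ uniformly over atoms $\mathfrak a$. Here $\mathfrak a$ is supported in a ball of radius $\varrho\le1$, $|\mathfrak a|\le\varrho^{-n}$, and $\int\mathfrak a=0$ if $\varrho<1$. Bounded frequencies are handled by the energy estimate. By \eqref{eq:one}, frequency $\lambda$ contributes at most $C\lambda^{\frac{n-1}2-m}I_\lambda$, where
\[
I_\lambda=\sum_Q\Av_\nu W_{Q,\nu}\|\Phi_\nu*\mathfrak a\|_{L^1(Q)} .
\]
We use two estimates, with some $\delta>0$:
\begin{align}
\sum_Q\sup_\nu\|\Phi_\nu*\mathfrak a\|_{L^1(Q)}&\le C\min(1,\lambda\varrho),\label{eq:at1}\\
\Av_\nu\|\Phi_\nu*\mathfrak a\|_{L^1}&\le C(\lambda\varrho)^{-\delta}\qquad\text{if }\lambda\varrho\ge1.\label{eq:at2}
\end{align}
For \eqref{eq:at1}, replace $\mathfrak a$ by its smooth projection to $|\xi|\sim\lambda$, whose $L^1$ norm is $O(\min(1,\lambda\varrho))$. Then use that $\sum_Q\sup_\nu\|\Phi_\nu(\cdot-y)\|_{L^1(Q)}\le C$ by \eqref{eq:plate}.

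For \eqref{eq:at2}, let $R\ge2$ and consider the box around the atom with half-sides $R\varrho$ along $\omega_\nu$ and $R(\varrho+\lambda^{-1/2})$ across. Outside it $\Phi_\nu*\mathfrak a$ has $L^1$ norm $O(1/R)$. Inside we use Cauchy--Schwarz and the bound $\Av_\nu\|\Phi_\nu*\mathfrak a\|_{L^2}\le C\lambda^{-(n-1)/4}\varrho^{-n/2}$, which follows from Plancherel's theorem. This gives
\[
CR^{n/2}\big(\lambda^{-1/2}+(\lambda\varrho)^{-1}\big)^{\frac{n-1}2}\le CR^{n/2}(\lambda\varrho)^{-\frac{n-1}4},
\]
and we take for $R$ a small power of $\lambda\varrho$.

By \eqref{eq:av} and \eqref{eq:at1} we have $I_\lambda\le C_\eta\lambda^\eta$, which proves the theorem for $m>(n-1)/2$. In cases (a) and (b) we obtain $I_\lambda\le C\lambda\varrho$ for $\lambda\varrho\le1$. For $\lambda\varrho\ge1$ we write $W\le R+R^{-1/8}W^{9/8}$ with $R=(\lambda\varrho)^{\delta/2}$, and find
\[
I_\lambda\le CR(\lambda\varrho)^{-\delta}+CR^{-1/8}\le C(\lambda\varrho)^{-\delta/16}.
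\]
Hence $\sum_\lambda I_\lambda\le C$, as required. \qed

\section{Proof of Proposition \ref{prop:hyp}}\label{sec:hyp}

We treat type (II). The other two cases are covered by the last assertion of Lemma \ref{lem:gauss}. As in \cite{Ha}, we distinguish the approach to the crossing, a short passage, and the departure. We shall not need to compute the transition amplitudes.

Let $E_0=E(t_0,z_0)$ and $\Psi=E_0\cdot f/|E_0|$. At $(t_0,z_0)$ the matrix $\partial_t\Psi+\{H_0,\Psi\}$ has eigenvalues $|E|\pm B>0$. We work in a fixed neighbourhood in which
\begin{equation}\label{eq:escape}
\partial_t\Psi+\{H_0,\Psi\}\ge c_1>0,\qquad |\Psi|\le|f|\le1/2.
\end{equation}
By \emph{rays} we mean trajectories of $a\pm|f|$ in $\{f\ne0\}$. They have bounded speed, and $\dot\Psi\ge c_1$ along them. We take $I$ and $\cO$ so small that everything below stays in this neighbourhood. Let $r(s,z)$ be the infimum of $|f|$, for times in $I$, over the two rays through $(s,z)$. It is zero if one of them reaches $f=0$.

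Changing the sign of $f$, we may restrict computations to $\mu=a+|f|$. With $e=f/|f|=(\cos\vartheta,\sin\vartheta)$ we have $\dot f=E+Be^\perp$ along a ray. Consequently the function $b=B|f|+E\cdot f^\perp$ satisfies
\begin{equation}\label{eq:b}
|f|^2\dot\vartheta=b,\qquad \dot b=\dot B|f|+\dot E\cdot f^\perp=:\beta .
\end{equation}
Here $\beta$ is a combination, with smooth coefficients, of functions of $f$ which are homogeneous of degree one. Hence $\beta$ is Lipschitz in $(t,z)$ and $|\beta|\le C|f|$.

\begin{lemma}\label{lem:ray}
Consider a piece of a ray on which $|f|$ attains its minimum $r>0$ at time $t_*$. Then $|f|\sim r+|t-t_*|$ on it, and the linearised flow between any two of its points satisfies $\|J\|\le C_\eta r^{-\eta}$ for every $\eta>0$.
\end{lemma}

\begin{proof}
The first claim follows from $r\le|f|\le r+C|t-t_*|$ and $|f|\ge|\Psi|\ge c_1|t-t_*|-r$. By \eqref{eq:b} we then have $|b|\le C(r+|t-t_*|^2)$, and therefore $\int|\dot\vartheta|\,dt\le C$.

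The linearised equation is
\[
\dot v=\big(|f|^{-1}\cN+O(1)\big)v,\qquad \cN=(e^\perp\cdot X_f)\otimes(e^\perp\cdot df).
\]
The antisymmetry of the Poisson bracket gives $\cN^2=0$, and we have just seen that $\cN$ has bounded total variation. For $0<\epsilon<1$, divide the ray into at most $C/\epsilon$ intervals, on each of which $\cN$ is within $\epsilon$ of one of its values $\cN_0$. On such an interval the norm $|v|+\epsilon^{-1/2}|\cN_0v|$ has logarithmic derivative at most $C\epsilon^{1/2}|f|^{-1}+C\epsilon^{-1/2}$ in absolute value. Since $\int|f|^{-1}dt\le C\log(1/r)$, we obtain $\|J\|\le C_\epsilon r^{-C\sqrt\epsilon}$.
\end{proof}

Fix a small $\delta>0$ and put $\rho=\lambda^{-1/2+\delta}$. Apply Lemma \ref{lem:dec} with $d=|f|$ to the block equation, and cut off the resulting symbols where $|f|\le\rho/2$. In the region $|f|\ge\rho$ the block equation becomes, up to negligible errors, a pair of scalar equations
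\begin{equation}\label{eq:scalar}
\big(hD_t+\Op_h(\mu+M)\big)v=0,\qquad\mu=a\pm|f|.
\end{equation}
The conjugating operators preserve molecules.

\begin{lemma}\label{lem:gauss}
Let $\gamma$ be a piece of a ray of $\mu$ on which $|f|\ge r\ge\rho$. Let $v$ solve \eqref{eq:scalar}, with $v(s)$ a molecule at $\gamma(s)$. Then, for every $\eta>0$, $r^\eta v(t)$ is a molecule at $\gamma(t)$, up to a negligible term. For the block equation of an eigenvalue of constant multiplicity the same holds with $r=1$.
\end{lemma}

\begin{proof}
Let $\alpha(t)$ solve $D_t\alpha+M_1(t,\gamma(t))\alpha=0$ with $\alpha(s)=1$. Since $M_1-M_1^*$ is bounded, so are $\alpha^{\pm1}$. Use \eqref{eq:frame} with $J(s)=1$ and with $\alpha\psi$ in place of $\psi$. Then $D_t\psi+R^w(t,X,D_X)\psi=0$, where
\[
R(t,w)=\alpha^{-1}\Big(h^{-1}(\mu-T_2\mu+M)(t,\gamma+h^{1/2}Jw)-M_1(t,\gamma)\Big)\alpha .
\]
Let $R'$ be $R$ cut off smoothly to $|w|\le\lambda^{\delta/8}$. There $|h^{1/2}Jw|=o(\rho)$ by Lemma \ref{lem:ray}. Taylor's formula and the symbol bounds of Lemma \ref{lem:dec} give, for every $k\geq0$,
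\[
|\nabla_w^kR'|+|\nabla_w^kh\partial_hR'|\le C_k\lambda^{-1/2+3\delta/8}\,\|J\|^{k+3}\,|f(t,\gamma(t))|^{-2}.
\]
By Lemma \ref{lem:ray}, $\int|f|^{-2}dt\le C/\rho=C\lambda^{1/2-\delta}$ and $\|J\|^{k+3}\le C_k\lambda^{\delta/2}$. So the right-hand side has bounded time integral for each $k$.

Commuting with $X$, $D_X$ and $h\partial_h$ and using Gronwall's inequality, we see that the solution of the equation with $R'$ is bounded in $\cS$, together with its derivative $h\partial_h$. The operator $(R-R')^w$ is negligible on such functions. Finally,
\[
\|\cM\psi\|_{(k)}\le C_k\|J\|^k\|\psi\|_{(k)}\le C_{k,\eta}r^{-\eta}\|\psi\|_{(k)}.
\]
In the case of constant multiplicity the same proof applies with $|f|$ replaced by $1$.
\end{proof}

If $r(s,z)\ge\rho$, the cost bound follows from Lemma \ref{lem:gauss}. Otherwise we show that the cost is $O(\lambda^{(n+3)\delta})$, which suffices since $\delta$ may be chosen small in terms of $\eta$. By time reversal we may assume $t\ge s$. There are three stages, and we stop as soon as time $t$ is reached.

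\smallskip
\emph{Approach.} If $|f(s,z)|>\rho$, split the molecule into its two scalar components. Follow each until the first time $t_1$ at which $|f|=\rho$ on its ray. By Lemma \ref{lem:gauss} it is then $\lambda^\delta$ times a molecule at a point $z_1$ with $|f(t_1,z_1)|\le\rho$. If $|f(s,z)|\le\rho$, put $(t_1,z_1)=(s,z)$.

\smallskip
\emph{Passage.} Return to the $2\times2$ block equation, with a molecule at $z_1$ as datum at time $t_1$. Write its solution as $e^{i\theta(t)/h}\pi_{z_1}\psi$, where $\dot\theta=-a(t_1,z_1)$ and $\theta(t_1)$ is the phase of the molecule. With $t=t_1+\rho t'$ and $\hbar=h/\rho^2\sim\lambda^{-2\delta}$, the equation is
\[
\big(\hbar D_{t'}+\Op_\hbar(G)\big)\psi=0,\qquad G(t',\zeta)=\rho^{-1}\big(H(t_1+\rho t',z_1+\rho\zeta)-a(t_1,z_1)\big).
\]
We consider $0\le t'\le4/c_1$. The value $G(0,0)$ and the derivatives of $G$ are bounded. Cut off $G$ at a large fixed radius in $\zeta$; the bound on its gradient does not depend on this radius. Lemma \ref{lem:escape} with the function $2+Ct'-\jp\zeta$ shows that $\psi$ stays localised in a ball $|\zeta|\le C$, so the cut-off is harmless.

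Apply the same lemma to $\rho^{-1}\Psi-c_1t'+2$, using \eqref{eq:escape}. It shows that at $t'=4/c_1$ the solution is localised in $\{\Psi\ge\rho\}$. By \eqref{eq:hder} and Duhamel's formula, $\|h\partial_h\psi\|_{L^2}\le C/\hbar$. Lemma \ref{lem:cost}, with $\mathfrak w$ constant and $\Gamma=\lambda^{2\delta}$, therefore bounds the cost by $C\lambda^{(n+1)\delta}$ throughout this stage. At its end, all the points in \eqref{eq:cost} can be taken in $\{\Psi\ge\rho\}$.

\smallskip
\emph{Departure.} On both rays issuing from such a point we have $|f|\ge\Psi\ge\rho$ at all later times. Lemma \ref{lem:gauss} applies and contributes a further factor $C\lambda^\delta$. This proves the cost bound.

\medskip
It remains to prove \eqref{eq:measure}, where $\rho>0$ is now arbitrary. By symmetry it is enough to consider forward rays of $a+|f|$. If $\Psi(s,z)<-\rho$, let $t_\rho(z)$ be the time at which the ray from $(s,z)$ reaches $\Psi=-\rho$. Up to that time $|f|\ge\rho$, so $t_\rho$ is smooth. The value of $b$ at that time is
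\[
\Theta(z)=b(s,z)+\int_s^{t_\rho(z)}\beta\,dt .
\]
For $s\le t'\le t\le t_\rho$ we have $|f(t')|\ge c_1(t_\rho-t')$ along the ray, and hence $|f(t)|\le C|f(t')|$. Lemma \ref{lem:ray} thus gives $\|J(t)\|\le C|f(t)|^{-1/2}$. Since $|\nabla t_\rho|\le C\|J(t_\rho)\|$, it follows that
\[
|\nabla_z(\Theta-b(s,\cdot))|\le C\int_s^{t_\rho}(t_\rho-t)^{-1/2}dt+C|f(t_\rho)|^{1/2}.
\]
This is as small as we please, uniformly in $\rho$, when $(s,z)$ is close to $(t_0,z_0)$.

Suppose that the ray from $(s,z)$ has $|f|\le\rho$ at a time $t_*\ge s$, and let $|z'-z|\le\rho$. If the segment $[z,z']$ lies in $\{\Psi(s,\cdot)<-\rho\}$, then $0\le t_*-t_\rho(z)\le C\rho$. In that case $|\Theta(z)|\le C\rho$, and so $|\Theta(z')|\le C\rho$. Otherwise $\Psi(s,z)\ge-C\rho$, so that $t_*-s\le C\rho$ and $|f(s,z')|\le C\rho$.

Now let $z'=(y,\omega)$. Since $f$ is a submersion on the sphere, the second alternative confines $\omega$ to a set of measure $O(\rho^2)$. For the first, choose a vector field $Y$, constant in local coordinates on the sphere, such that $Yf$ is close to $-E_0^\perp$ and $Y\Psi\ne0$ near the base point. As $|E|>|B|$,
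\[
Yb=(Be-E^\perp)\cdot Yf+O(|f|)\ge c>0 .
\]
Each integral line of $Y$ meets $\{\Psi<-\rho\}$ in an interval, and on it $Y\Theta\ge c/2$. The set where $|\Theta|\le C\rho$ therefore has measure $O(\rho)$. \qed

\section{Proof of Proposition \ref{prop:ell}}\label{sec:ell}

We pass to the block equation in a tube around $\gamma_0$. Let $r=\dist(z,\Sigma_s)$, and let $\gamma$ be the guiding curve through the point of $\Sigma_s$ nearest to $z$. Then $|\gamma-\gamma_0|\le C|z-\gamma_0(s)|$ on $[0,T]$.

Split the phase space coordinates into $z_1=(x_1,\xi_1)\in\R^2$ and the remaining ones $z'$. Apply \eqref{eq:frame} with the Hamiltonian $a_0$ of \eqref{eq:a0}, choosing $J(s)$ so that it maps $\{z_1=0\}$ onto $T_{\gamma(s)}\Sigma_s$. Then $J(t)$ maps $\{z_1=0\}$ onto $T_{\gamma(t)}\Sigma_t$ for all $t$. The symbol becomes
\begin{equation}\label{eq:normal}
\ell(t,z_1)+R(t,z)+hH_1(t,z;h),
\end{equation}
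where $\ell$ and $R$ are real symmetric, $\ell$ is linear in $z_1$, and $R$ vanishes to second order at $z=0$. The eigenvalues of $\ell$ are $\ell_\pm=-\kappa\cdot v\pm|v|$, where $v=df(Jz)$. Since $|\kappa|<1$,
\begin{equation}\label{eq:elliptic}
\pm\ell_\pm(t,z_1)\sim|z_1| .
\end{equation}
The new datum is a molecule at a point $z^0$ with $|z^0|\sim|z_1^0|\sim r$. The substitution changes costs only by constant factors. We put $\delta=1/(4n+8)$ and distinguish two cases.

\medskip
\noindent\textit{The case $r\le\lambda^{-1/2+\delta}$.}
Cut off $R$ and $H_1$ to $|z|\le\lambda^{-1/4}$. In the variable $w=h^{-1/2}z$ the equation is $\cP\psi=0$, where
\[
\cP=D_t+h^{-1/2}G^w(t,X,D_X),\qquad G=\ell(t,w_1)+h^{1/2}G_1(t,w).
\]
Let $\cG^k$ be the Shubin class defined by $|\partial^\alpha b|\le C_\alpha\jp w^{k-|\alpha|}$. Then $G_1$ is bounded in $\cG^2$, and $G_1-G_1^*$ is bounded in $S(1)$. Moreover $h^{1/2}G_1$ is $O(\lambda^{-1/4})$ in $\cG^1$, as are its derivatives $\partial_t$ and $h\partial_h$.

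By \eqref{eq:elliptic}, the symbols $G$ and $w'$ form a uniformly elliptic overdetermined system in $\cG^1$. The elliptic estimate \cite[Chapter IV]{Sh} shows that $\|\psi\|_{(k)}$ is equivalent to the sum of the $L^2$ norms of all products of at most $k$ of the corresponding operators, applied to $\psi$. The commutators of these operators with $\cP$ have, up to constant factors, the symbols $\partial_tG$ and $\nabla_{w'}G_1$, which are bounded in $\cG^1$. The energy estimate therefore gives
\begin{equation}\label{eq:shubin}
\|\psi(t)\|_{(k)}\le C_k\Big(\|\psi(s)\|_{(k)}+\int_0^T\|\cP\psi\|_{(k)}\Big).
\end{equation}

Remove the phase $e^{i\theta/h}$ from the datum. Then \eqref{eq:shubin} yields $\|\psi(t)\|_{(k)}\le C_k\lambda^{k\delta}$ for all $k$. Hence $\psi$ is localised in $|z|\le\lambda^{-1/2+2\delta}$, and the cut-off is harmless. The symbol $h\partial_h(h^{-1/2}G)$ is $O(\lambda^{1/2})$ in $\cG^1$, so \eqref{eq:shubin} also gives $\|h\partial_h\psi(t)\|_{(k)}\le C_k\lambda^{1/2+(k+1)\delta}$. By \eqref{eq:cost2} with $\Gamma=\lambda^{1/2}$, the cost is at most
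\[
C\lambda^{1/4+(n+2)\delta}=C\lambda^{1/2}\le C(r+\lambda^{-1/2})^{-7/4}.
\]

\medskip
\noindent\textit{The case $r\ge\lambda^{-1/2+\delta}$.}
Put $z=r\zeta$ and $\hbar=h/r^2\le8\lambda^{-2\delta}$. After division by $r$, the operator is
\[
r\hbar D_t+\Op_\hbar\big(\ell(t,\zeta_1)+r^{-1}R(t,r\zeta)+r\hbar H_1(t,r\zeta;r^2\hbar)\big).
\]
Fix a large constant $C_1$. For small $r$, Lemma \ref{lem:dec} with $d=1$ applies in the region $|\zeta|<C_1$, $|\zeta_1|>1/C_1$. The data are smooth in $r$ down to $r=0$, where they are Hermitian and independent of $\zeta'$. We thus obtain two scalar equations $\cP\psi=0$ of the form
\begin{equation}\label{eq:model}
\cP=D_t+\frac1{r\hbar}\Op_\hbar(q),\qquad q=\mu_\hbar(t,\zeta_1)+rg_\hbar(t,\zeta).
\end{equation}
Here $\mu_\hbar=\mu+O(\hbar)$ is real, $\mu=\ell_\pm$, and $g_\hbar=g+O(\hbar)$ with $g$ real. All bounds are uniform in $r$ and stable under $\partial_t$, $\partial_\zeta$ and $\hbar\partial_\hbar$.

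To extend $q$ to $\R^{2n}$, we cut off $\mu$ near $\zeta_1=0$, multiply $\mu_\hbar-\mu$ by a compactly supported function of $\zeta_1$, and multiply $g_\hbar$ by a compactly supported function of $\zeta$. Then $\cP-\cP^*$ is uniformly bounded on $L^2$. It suffices to consider one equation \eqref{eq:model}, with a molecule at $z^0/r$ as datum.

Let $q_0=\mu+rg$, and let $\zeta(t)$ be the trajectory of $q_0/r$ with $\zeta(s)=z^0/r$. We check that it stays where no cut-off was made. In the variable $z$ it is a trajectory of an eigenvalue $\widetilde\mu$ of $\ell+R$, and along it
\[
\widetilde\mu=\ell_\pm+O(|z|^2),\qquad \frac{d\widetilde\mu}{dt}=\partial_t\widetilde\mu=O(|z_1|+|z|^2),\qquad \dot z'=O(|z|).
\]
Since $|\widetilde\mu|+|z'|\sim|z|$, Gronwall's inequality gives $|z|\le Cr$. Then $|d\widetilde\mu/dt|\le C|\widetilde\mu|+Cr^2$, and so $|\widetilde\mu|\ge cr$. Thus $|\zeta(t)|\sim|\zeta_1(t)|\sim1$, with constants independent of $C_1$.

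The variable $\zeta_1$ rotates with speed about $1/r$, while $Y=(\mu,\zeta')$ varies slowly. We now apply one step of the averaging method \cite[\S52]{Ar}. For a function $b(t,\zeta)$ write
\[
\dot b=\partial_tb+r^{-1}\{q_0,b\},\qquad b_t=b(t,\zeta(t)).
\]
The set $\cT_t=\{|Y-Y_t|\le c\}$ is a neighbourhood of a circle and, for large $C_1$, lies where no cut-off was made. Near it we introduce an angle $\vartheta$, with $\{\mu,\vartheta\}=\Omega(t,\mu)$ and $|\Omega|\sim1$, so that $(Y,\vartheta)$ are coordinates. The function $\dot Y=\partial_tY+\{g,Y\}$ is bounded there. Let $\overline Y(t,Y)$ be its mean in $\vartheta$, and let $y$ be the solution of $\Omega\,\partial_\vartheta y=\overline Y-\dot Y$ with mean zero. On $\cT_t$ we have
\begin{equation}\label{eq:averaging}
\dot Y+r\dot y=\overline Y(t,Y)+rb',\qquad r\dot\vartheta=\Omega(t,\mu)+rb'',
\end{equation}
where $b'$ and $b''$ are bounded with all their $\zeta$-derivatives. Let
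\[
\Xi=\big(\sin(\vartheta-\vartheta_t),\,1-\cos(\vartheta-\vartheta_t)\big),\qquad Z=\big(Y-Y_t+r(y-y_t),\ r\Xi\big),
\]
with $y$ and $\Xi$ cut off outside a fixed neighbourhood of the sets $\cT_t$. Let $\cI$ be the set of combinations of the components of $Z$ with coefficients bounded in $S(1)$. Let $\cL$ be the class of symbols $b$ with $b(0)$ bounded and $\nabla b$ bounded in $S(1)$.

\begin{lemma}\label{lem:ideal}
For small $r$, the set $\cI$ is also generated by $Y-Y_t$ and $r\Xi$. It contains every $b\in\cL$ which vanishes on $\cT_t$, and it contains $r(b-b_t)$ for every $b\in\cL$. Moreover, the components of $\dot Z$ belong to $\cI$.
\end{lemma}

\begin{proof}
The map $(Y-Y_t,\Xi)$ is an immersion at $\zeta(t)$, and its modulus is comparable to $|\zeta-\zeta(t)|$ on all of $\R^{2n}$. Hence $b-b_t$ is an $S(1)$-combination of its components for every $b\in\cL$. Applying this to $y$, we see that $Z$ is obtained from $(Y-Y_t,r\Xi)$ by a block triangular matrix in $S(1)$ with diagonal blocks $1+O(r)$ and $1$. This matrix is invertible, which proves the first and the third assertion. The second follows by division, since $|Y-Y_t|\ge c\jp\zeta$ outside $\cT_t$.

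Finally, $\dot Z\in\cL$ and $\dot Z$ vanishes at $\zeta(t)$. By \eqref{eq:averaging}, on $\cT_t$ its components are combinations of $\overline Y(t,Y)-\overline Y(t,Y_t)$, $\Omega(t,\mu)-\Omega(t,\mu_t)$, $r(b'-b'_t)$ and $r(b''-b''_t)$. The assertions already proved show that they lie in $\cI$.
\end{proof}

Let $\widehat Z_j=\hbar^{-1/2}\Op_\hbar(Z_j)$, except that in the first component we replace the function $\mu$ by $\mu_\hbar$. With this choice, the large part $(r\hbar)^{-1}\Op_\hbar(\mu_\hbar)$ of $\cP$ commutes exactly with the quantisations of $\mu_\hbar$ and $\zeta'$. All other non-constant terms of $Z$ carry a factor $r$. Therefore $i[\cP,\widehat Z_j]$ has symbol $\hbar^{-1/2}\dot Z_j$ modulo $\hbar^{1/2}S(1)$, uniformly in $r$. By Lemma \ref{lem:ideal},
\[
[\cP,\widehat Z_j]=\sum_l\Op_\hbar(c_{jl})\widehat Z_l+\Op_\hbar(c_j),\qquad c_{jl},c_j\in S(1).
\]
Commutation with $\widehat Z_j$ preserves $\Op_\hbar S(1)$. Let $\tn\psi_k$ be the sum of the norms $\|\widehat Z_{j_1}\cdots\widehat Z_{j_l}\psi\|_{L^2}$ over $0\le l\le k$. The energy estimate and Gronwall's inequality give
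\begin{equation}\label{eq:module}
\tn{\psi(t)}_k\le C_k\Big(\tn{\psi(s)}_k+\int_0^T\tn{\cP\psi}_k\Big).
\end{equation}
Since $Z$ vanishes at $\zeta(s)$, our solution satisfies $\tn{\psi(t)}_k\le C_k$ for all $k$.

These norms control weighted integrals in phase space. For $\phi'\in\cS$ we have $\widehat Z_j\pi_{r\zeta}\phi'=\hbar^{-1/2}Z_j(\zeta)\pi_{r\zeta}\phi'+\pi_{r\zeta}\phi''$, with $\phi''$ bounded in $\cS$ uniformly in $\zeta$. Iterating this identity and using Bessel's inequality for such families, we get
\begin{equation}\label{eq:weighted}
\hbar^{-n}\int\jp{\hbar^{-1/2}Z(\zeta)}^{2k}\,|\jp{\psi,\pi_{r\zeta}\phi'}|^2\,d\zeta\le C_k\tn\psi_k^2 .
\end{equation}
In particular $\psi(t)$ is localised in $\cT_t$. This justifies the cut-offs and proves the localisation statement of the proposition. Also, $|Z|\sim|Y-Y_t|+r|\Xi|$ by Lemma \ref{lem:ideal}. Using the coordinates $(Y,\vartheta)$ on $\cT_t$, we find
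\begin{equation}\label{eq:volume}
\hbar^{-n}\int\jp{\hbar^{-1/2}Z}^{-2n-2}\,d\zeta\le C/r .
\end{equation}

It remains to control the dependence on $h$. Define a centre by
\[
\zeta_c(t)=\zeta(t)\quad\text{if }r\ge\lambda^{-1/5},\qquad \zeta_c(t)=0\quad\text{if }r<\lambda^{-1/5}.
\]
Let $\cN$ be the operator $h\partial_h$ conjugated by $e^{i\theta(t)/h}\pi_{r\zeta_c(t)}$, where $\theta(s)$ is the phase of the datum.

\begin{lemma}\label{lem:hder}
For a suitable $\theta(t)$ we have $\tn{\cN\psi(t)}_k\le C_kr^{-5/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:hder} and the remark after \eqref{eq:frame},
\[
\cP\cN\psi=-\frac1{r\hbar}\Op_\hbar(e)\psi,\qquad e=\big(\hbar\partial_\hbar+\tfrac12(\zeta-\zeta_c)\cdot\nabla-1\big)(q-l).
\]
If $\zeta_c=\zeta(t)$, we choose $\theta$ so that $l=T_1q_0$. If $\zeta_c=0$, then $l$ is a real function of $t$ which we may prescribe by the choice of $\theta$. Write $e=e_0+\hbar e_1$, where $e_0$ is given by the same formula with $q_0$ in place of $q$, and $e_1\in S(1)$.

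Let $r\ge\lambda^{-1/5}$. The operator $\frac12(\zeta-\zeta_c)\cdot\nabla-1$ annihilates quadratic forms in $\zeta-\zeta_c$. Hence $e_0=\sum_{|\alpha|=3}c_\alpha(\zeta-\zeta(t))^\alpha$ with $c_\alpha\in S(1)$. The components of $r(\zeta-\zeta(t))$ lie in $\cI$, so
\[
\tn{\cP\cN\psi}_k\le\frac C{r\hbar}\big(\hbar^{3/2}r^{-3}+\hbar\big)\tn\psi_{k+3}\le C\big(h^{1/2}r^{-5}+r^{-1}\big)\le Cr^{-5/2}.
\]
Moreover $\tn{\cN\psi(s)}_k\le C_k$.

Let $r<\lambda^{-1/5}$, and choose $l$ so that $e_0$ vanishes at $\zeta(t)$. On $\cT_t$ Euler's identity gives $e_0=-\frac12(\mu-\mu_t)+r(b-b_t)$ with $b\in S(1)$. Thus $e_0\in\cI$ by Lemma \ref{lem:ideal}, and
\[
\tn{\cP\cN\psi}_k\le\frac{C\hbar^{1/2}}{r\hbar}\tn\psi_{k+1}\le Ch^{-1/2}\le Cr^{-5/2}.
\]
In this case $\tn{\cN\psi(s)}_k\le C_k\hbar^{-1/2}\le C_kr^{-5/2}$, as in \eqref{eq:dphi}. In both cases the claim follows from \eqref{eq:module}.
\end{proof}

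We finally apply Lemma \ref{lem:cost} with $z_0=r\zeta_c(t)$, $\Gamma=r^{-5/2}$, and the weight $\jp{\lambda^{1/2}rZ}^{n+1}$ translated to this centre. The factor $h^{-1/2}|z|$ in \eqref{eq:dphi} equals $\hbar^{-1/2}|\zeta-\zeta_c|$, which is at most $C\Gamma\jp{\hbar^{-1/2}Z}$ for either choice of centre. So, up to a constant, the hypothesis of the lemma follows from \eqref{eq:weighted} and Lemma \ref{lem:hder}. By \eqref{eq:volume}, the cost is at most $Cr^{-5/4}r^{-1/2}=Cr^{-7/4}$. \qed

\section{Proof of Theorem \ref{thm:Maxwell}}

The unknown $(\varepsilon^{1/2}\mathbf E,\mathbf H)$ satisfies a system of the form \eqref{eq:L}. The eigenvalue $0$ has constant multiplicity two. For $\tau\ne0$ we have $\Delta=\tau^6P(x,\xi/\tau)/\det\varepsilon$, where $P$ is Fresnel's polynomial. In the basis $e_1,e_2,e_3$ it reads
\[
P(x,v)=|v|^2(\varepsilon v\cdot v)-\sum_{j=1}^3\varepsilon_j(\operatorname{tr}\varepsilon-\varepsilon_j)v_j^2+\varepsilon_1\varepsilon_2\varepsilon_3 .
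\]
The remaining multiple characteristics are $\xi=\pm\tau k(x)$, with $k$ as in \eqref{eq:axes}; see, for example, \cite[Appendix B]{MZ}. The sign does not affect $\mathcal D$, so we take it to be $+$.

The polynomial $P$ is even in $v_2$, and for $v_2=0$ it equals $(|v|^2-\varepsilon_2)(\varepsilon v\cdot v-\varepsilon_1\varepsilon_3)$. Both factors vanish at $k$. The coefficient of $v_2^2$ there is $-d$, where $d=(\varepsilon_2-\varepsilon_1)(\varepsilon_3-\varepsilon_2)$. Hence $P(x,k+v)=\mathcal Qv\cdot v+O(|v|^3)$, with
\[
\mathcal Qv\cdot v=4(k\cdot v)(\varepsilon k\cdot v)-d\,(e_2\cdot v)^2 .
\]
The vectors $k,\varepsilon k,e_2$ form a basis, so $\det\mathcal Q>0$ and the point is conical.

The components of $\xi-\tau k(x)$ have Poisson brackets $-\tau(\partial_ik_j-\partial_jk_i)$. Up to a real factor, the non-zero eigenvalues of $F$ are therefore those of $v\mapsto\mathcal Q(\curl k\times v)$. This matrix has zero trace and determinant, and its second invariant is
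\[
\det\mathcal Q\;(\mathcal Q^{-1}\curl k\cdot\curl k)=\det\mathcal Q\;(\alpha\beta-\gamma^2/d)=-\mathcal D\det\mathcal Q/d .
\]
Its eigenvalues are $0$ and $\pm(\mathcal D\det\mathcal Q/d)^{1/2}$. Thus the point is of type (II) if $\mathcal D>0$ and of type (III) if $\mathcal D<0$, and the estimates follow from Theorem \ref{thm:main}.

For sharpness, let $\mu$ be the smallest positive eigenvalue of $A$. It satisfies $\mu\ge\varepsilon_3^{-1/2}|\xi|$, with equality at $\xi=e_1$, where it is simple. Its Hessian in $\xi$ therefore has rank two at that point, and the discussion after Theorem \ref{thm:main} applies. \qed

\end{document}
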